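\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\shN}{\mathcal{N}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\shA}{\mathcal{A}}
\newcommand{\shU}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\KO}{\widetilde{KO}}

\begin{document}

\title[Dual Complexes of Maximal Dimension]
{Dual Complexes of Maximal Dimension and Pontryagin Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

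\section*{Introduction.}

In \cite{Ko1}, Koll\'ar constructed, for each closed connected surface,
a three-dimensional log canonical singularity having that surface as its
\emph{dual complex}. This complex records how the divisors of
discrepancy $-1$ on a resolution meet. For a singularity of dimension
$n+1$ it has dimension at most $n$. The singularities for which equality
holds are the higher-dimensional analogues of surface cusps, and the
local counterparts of maximal degenerations of Calabi-Yau manifolds.

Which $n$-manifolds arise from such singularities? In the global setting
the topology is severely restricted: the dual complex of a projective
log Calabi-Yau pair has no rational cohomology in intermediate degrees
\cite{KX}. Our main result is that locally every smooth manifold occurs.

\begin{theorem}
\label{main}
Let $M$ be a compact connected smooth manifold of dimension $n\ge 1$,
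possibly with boundary. There is a normal complex affine variety $X$ of
dimension $n+1$ and a point $0\in X$ with the following properties.
\begin{enumerate}
\item[(a)] $X$ is log canonical, $X\setminus\{0\}$ is klt, and
$2K_X\sim 0$. If $M$ is closed and orientable, then $K_X\sim 0$.
\item[(b)] The dual complex $\D(0\in X)$ is PL homeomorphic to $M$.
\item[(c)] If $\pi:X'\to X$ is a resolution, then
$R^i\pi_*\shO_{X'}\cong H^i(M,\CC)$ for $i>0$.
\end{enumerate}
\end{theorem}

The dimension of $X$ is the least possible. As PL manifolds of dimension
at most seven are smoothable, the theorem covers all compact connected
PL manifolds in that range. It also shows that rational log canonical
singularities can have dual complexes of any finite $\QQ$-acyclic
homotopy type (Corollary \ref{rational}).

The natural way to attempt such a result is to cut $M$ into smooth
lattice polytopes, with $n+1$ of them at each vertex. The associated
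toric varieties then glue to a normal crossing Calabi-Yau variety, which
one can try to contract to a point. Figueroa and Moraga \cite{FM} call
such a decomposition a \emph{smooth polyhedral complex}. Our second
result is that this cannot work in general.

\begin{theorem}
\label{obstruction}
The underlying space of a smooth polyhedral complex is a closed
topological manifold whose rational Pontryagin classes of positive
degree all vanish.
\end{theorem}

In particular, no closed oriented manifold of non-zero signature is
homotopy equivalent to a smooth polyhedral complex. So the problem is to
find a source of characteristic classes. We obtain them from finite
quotients. The underlying space of a flat orbifold can be a manifold
with non-zero Pontryagin classes, as is the case for symmetric powers of
an elliptic curve. In fact, every stable tangent bundle appears in this
way. Write $T^s=(\RR/\ZZ)^s$.

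\begin{theorem}
\label{flat}
Let $M$ be as in Theorem \ref{main}. For some $c$, and $s=n+c$, there is
a group $G$ of signed permutations of the coordinates of $T^s$, a
$G$-manifold $\Omega$, and an equivariant local homeomorphism
$\delta:\Omega\to T^s$, such that the polyhedron $\Omega/G$ is PL
homeomorphic to $M\times\RR^c$.
\end{theorem}

This is deduced from the Becker-Segal splitting of $BO$ and the
Barratt-Priddy-Quillen theorem. To pass from it to Theorem \ref{main},
we view $T^s$ as the dual complex of a degenerating product of elliptic
curves, and use $\delta$ to unfold a neighbourhood of the central fibre.
We partition the components near $M$ into $c+1$ classes, with local
equations $x_0,\ldots,x_c$. The locus $Z=\{x_0=\cdots=x_c=0\}$ is then a
projective Calabi-Yau variety of dimension $n$. We deform it by
equations $x_j=tu_j$, where $t$ is the fibre coordinate of a very
negative line bundle. Finally we contract $Z$ and divide by $G$.

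A number of earlier constructions are relevant here. The cusps of
Tsuchihashi \cite{Ts} have aspherical dual complexes. Kapovich and
Koll\'ar \cite{KK} and Koll\'ar \cite{Ko2} realized arbitrary groups and
complexes by normal singularities, without the control of the canonical
class needed for log canonicity. Figueroa and Moraga \cite{FM} showed
that a closed three-manifold embedded in $\RR^4$ is homotopy equivalent
to a smooth polyhedral complex, and obtained four-dimensional log
canonical singularities from this. Symmetric products were used by Brown
and Mazzon \cite{BM} to identify certain dual complexes of hyperk\"ahler
degenerations with $\CC\PP^k$. Making a local complete intersection into
an exceptional divisor with very negative normal bundle is the method of
\cite{Ko1}, of which we need an equivariant form. The toric description
of the equations $x_j=tu_j$ is the one Gross gives for degenerations
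defined by nef-partitions in \cite[\S 2]{Gr}.

We should mention two limitations. The singularities of Theorem
\ref{main} are in general not isolated, although $0$ is their only log
canonical centre. Also, we do not know whether a non-smoothable PL
manifold can occur.

The paper is arranged as follows. \S 1 collects the background we use.
Theorem \ref{flat} is proved in \S 2. The variety $Z$ is constructed in
\S 3, and the singularity in \S 4. In \S 5 we give an example and prove
Theorem \ref{obstruction}.

\section{Review}

We work over $\CC$ and follow the terminology of \cite{KM}.

\begin{definition}
Let $X$ be log canonical, with $0$ as its only non-klt point. On a log
resolution of $X$, let $E$ be the sum of the divisors of discrepancy
$-1$. Then $\D(0\in X)$ is the complex with one $k$-simplex for each
connected component of an intersection of $k+1$ components of $E$.
\end{definition}

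By \cite[Proposition 11]{dFKX}, this is independent of the resolution up
to PL homeomorphism, and agrees with the dual complex of a dlt
modification.

A toroidal embedding without self-intersection has a conical complex,
whose rational subdivisions define log crepant modifications
\cite{KKMS}. If a finite group $G$ acts, every rational subdivision has
a refinement which is invariant, projective and non-singular; see
\cite{KKMS} and \cite{AW}. After two further barycentric subdivisions,
the dual complex of the boundary and its quotient by $G$ are both
simplicial complexes, and no two vertices of a simplex lie in the same
orbit. We call such a subdivision \emph{admissible}.

The following local model is a special case of those in \cite[\S 2]{Gr}.
Let $\sigma=\sigma_0\sqcup\cdots\sqcup\sigma_c$ be a partition of a
finite set into non-empty subsets. On $\CC^{\sigma}$, with coordinates
$z_v$, put
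\[
x_j=\prod_{v\in\sigma_j}z_v,\qquad
W_{\sigma}=\{x_0=\cdots=x_c=0\}.
\]
This is a reduced complete intersection. Its components are smooth, and
the conductor on each is a simple normal crossing divisor.

\begin{lemma}
\label{local}
Let $u_0,\ldots,u_c$ be units at the origin of $\CC^{\sigma}\times\CC$.
The germ defined by $x_j=tu_j$, $0\le j\le c$, is analytically a germ of
a normal toric variety, with reduced toric boundary $\{t=0\}$. Its cone
is the cone over the product of the simplices with vertex sets
$\sigma_0,\ldots,\sigma_c$.
\end{lemma}

Proof. Dividing one coordinate from each $\sigma_j$ by $u_j$, we may
assume $u_j=1$. We obtain a complete intersection which is a torus for
$t\ne 0$ and is smooth at the smooth points of $W_{\sigma}$. So it is
normal and toric. Its cone consists of those
$a\in\RR_{\ge0}^{\sigma}$ for which $\sum_{v\in\sigma_j}a_v$ is
independent of $j$. \qed
\medskip

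We also need two results from homotopy theory. Write
$Q=\Omega^{\infty}\Sigma^{\infty}$. For a real vector bundle $\zeta$,
let $[\zeta]$ denote the class of $\zeta$ minus its rank in $\KO$.

\begin{theorem}[Becker \cite{Be}; see also Segal \cite{Se1}]
\label{becker}
The infinite loop map $Q(BO(2))\to BO$ defined by the universal plane
bundle $\eta$ has a right homotopy inverse. Thus if $M$ is a finite
connected complex and $\xi\in\KO(M)$, there is a stable map
$g:\Sigma^{\infty}M\to\Sigma^{\infty}BO(2)$ with $g^*[\eta]=\xi$.
\end{theorem}

Let $I=(-1/2,1/2)\subset T^1$. For a connected manifold $V$, set
\[
C_{m,l}=\{(v_i,y_i)_{1\le i\le m}\in (V\times I^l)^m\ |\
\hbox{the $y_i$ are distinct}\}/S_m.
\]
For $l\ge3$ this has fundamental group $\pi_1(V)\wr S_m$. A vector
bundle $\zeta$ on $V$ gives a bundle $\zeta^{[m]}$ on $C_{m,l}$ with
fibre $\bigoplus_i\zeta_{v_i}$. Let $C_{\infty}$ be the homotopy colimit
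as $m,l\to\infty$.

\begin{theorem}[Barratt-Priddy, Quillen, Segal; see \cite{Se2},
\cite{MS}, \cite{RW}]
\label{bpq}
The base point component $Q_0(V_+)$ is the plus construction of
$C_{\infty}$ with respect to the commutator subgroup. For every $\zeta$,
the infinite loop map $Q(V_+)\to\ZZ\times BO$ defined by $\zeta$ induces
the class $[\zeta^{[m]}]$ on $C_{m,l}$.
\end{theorem}

\section{The flat orbifold construction}

\begin{definition}
A \emph{flat presentation} of a real analytic manifold $U$ consists of a
group $G$ of signed permutations of the coordinates of $T^s$, a
Hausdorff $G$-manifold $\Omega$, an equivariant local homeomorphism
$\delta:\Omega\to T^s$, and a real analytic map $\Omega\to U$ inducing a
homeomorphism $\Omega/G\to U$. Here $\Omega$ carries the flat structure
pulled back by $\delta$.
\end{definition}

Products and open subsets inherit flat presentations. Our aim is to show
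that the tangent bundles of these manifolds are universal. We first do
this for stable maps.

\begin{lemma}
\label{stable}
Let $M$ be a finite connected complex and $\xi\in\KO(M)$. There is a
connected manifold with a flat presentation $V=O/H$, where $O$ is an
open subset of $T^e$ and $e$ is even, and a stable map
$f:\Sigma^{\infty}M\to\Sigma^{\infty}V$ with $f^*[TV]=\xi$.
\end{lemma}

Proof. View $T^2$ as the elliptic curve $E=\CC/(\ZZ+i\ZZ)$, and set
\[
V_k=\bigl(\operatorname{Sym}^kE\times(I^r\setminus\{0\})\bigr)/(\ZZ/2),
\]
where the involution acts by complex conjugation on the first factor and
by $-1$ on the second. This is a manifold, and it is the quotient of an
open subset of $T^{2k+r}$ by a group of signed permutations.

The fibre over $0$ of the sum map $\operatorname{Sym}^kE\to E$ is
$\CC\PP^{k-1}$ with its standard real structure. Along it, the tangent
bundle of $\operatorname{Sym}^kE$ is topologically
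$T\CC\PP^{k-1}\oplus\CC\cong\shO(1)^{\oplus k}$, compatibly with
conjugation. So $V_k$ contains
\[
D=(\CC\PP^{k-1}\times S^{r-1})/(\ZZ/2),
\]
and $[TV_k|_D]=k[\eta]+r[\lambda]$. Here $\eta$ is the plane bundle to
which $\shO(1)$ descends, and $\lambda$ is the line bundle of the double
cover. Adding the point $0\in E$ to a divisor embeds $D$ in $V_{k+1}$ as
well, and $[TV_{k+1}|_D]=(k+1)[\eta]+r[\lambda]$.

Let $V=V_k\times V_{k+1}$, and let $i_1,i_2:D\to V$ be the inclusions
into the two factors. Then $i_2^*[TV]-i_1^*[TV]=[\eta]$. The orthonormal
frame bundle of $\eta$ is $S^{2k-1}\times S^{r-1}$, so the classifying
map $D\to BO(2)$ is highly connected when $k$ and $r$ are large. The
stable map $g$ of Theorem \ref{becker} therefore lifts to $D$, and we
take $f=(i_2-i_1)\circ g$. \qed
\medskip

Theorem \ref{bpq} will turn $f$ into an actual map to a plus
construction. The next lemma lets us remain among manifolds with flat
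presentations.

\begin{lemma}
\label{kill}
Let $V$ be as in Lemma \ref{stable}, let $m\ge5$, and let $l\ge4$ be
even. There is a manifold $U$ with a flat presentation and a map
$j:C_{m,l}\to U$ such that $j^*[TU]=[TC_{m,l}]$ and $j_*$ is trivial on
$S_m\subseteq\pi_1(C_{m,l})$.
\end{lemma}

Proof. Write $e+l=2d$, and group the coordinates in pairs, so that
$O\times I^l\subseteq E^d$. Then $U_1:=C_{m,l}$ is the quotient of an
open set $O_1\subseteq(E^d)^m$ by $H_1=H\wr S_m$.

Choose points $a_1,a_3,\ldots,a_m\in O\times I^l$ having trivial
stabilizers in $H$ and distinct images in $I^l$. The stabilizer of
$a=(a_1,a_1,a_3,\ldots,a_m)$ in $H_1$ is the group $H_0$ of order two
exchanging the first two factors $E^d$. Let $H_2=(\ZZ/2)^d\supseteq H_0$
exchange the $d$ coordinates of these two factors separately. Let $O_2$
be a small $H_2$-invariant polydisc centred at $a$. Then $U_2=O_2/H_2$
is a product of discs and symmetric squares of discs, hence a
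contractible complex manifold.

For small $\epsilon>0$, and $\mathbf{1}=(1,\ldots,1)$, consider the
circle
\[
\gamma(\theta)=(a_1+\epsilon e^{i\theta}\mathbf{1},\
a_1-\epsilon e^{i\theta}\mathbf{1},\ a_3,\ldots,a_m)
\]
in $O_1\cap O_2$. The group $H_0$ acts freely on it, and every other
element of $H_1$ or $H_2$ moves it off itself. A thin $H_0$-invariant
tube $O_0$ around it has the same properties. So $U_0=O_0/H_0$ is an
open subset of both $U_1$ and $U_2$. The image of
$\gamma|_{[0,\pi]}$ is a loop in $U_0$, which represents a transposition
in $\pi_1(U_1)$ up to conjugacy.

Now form the open double mapping cylinder
\[
U=\bigl(U_1\times(0,\tfrac13)\bigr)\cup\bigl(U_0\times(0,1)\bigr)\cup
\bigl(U_2\times(\tfrac23,1)\bigr).
\]
It is Hausdorff, since over $(0,2/3)$ it is open in $U_1\times\RR$, and
over $(1/3,1)$ it is open in $U_2\times\RR$. Let $G$ be generated by
$H_1$ and $H_2$. Then $G\times_{H_0}O_0$ is open in both
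$G\times_{H_1}O_1$ and $G\times_{H_2}O_2$, compatibly with the maps to
$(E^d)^m$. Gluing these three manifolds by the same formula gives a flat
presentation of $U$. Let $j$ be the inclusion of $U_1\times\{1/6\}$. It
kills a transposition, since $U_2$ is contractible, and hence kills
$S_m$. \qed

\begin{proposition}
\label{universal}
Let $M$ be a finite connected complex and $\xi\in\KO(M)$. There is a
manifold $U$ with a flat presentation and a map $M\to U$ pulling $[TU]$
back to $\xi$.
\end{proposition}

Proof. Take $V$ and $f$ from Lemma \ref{stable}. Identify
$\Sigma^{\infty}V$ with the fibre of
$\Sigma^{\infty}V_+\to\Sigma^{\infty}S^0$. Then $f$ is adjoint to a map
$\varphi:M\to Q_0(V_+)$. For each bundle $\zeta$ on $V$, this map pulls
back the class defined by $\zeta$ to $f^*[\zeta]$.

The commutator subgroup of $\pi_1(V)\wr S_{\infty}$ is normally
generated by the alternating group $A_5$. Let $A$ be a finite acyclic
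two-dimensional complex whose fundamental group maps onto $A_5$, such as
a spine of the Poincar\'e sphere. Realize this homomorphism by a map
$A\to C_{5,4}$. By Theorem \ref{bpq}, $Q_0(V_+)$ is equivalent to the
mapping cone of $A\to C_{\infty}$. Since $M$ is finite, $\varphi$
factors through the mapping cone $C^+$ of $A\to C_{m,l}$, for some $m$
and some even $l$. Note that $\KO(C^+)\cong\KO(C_{m,l})$. As
$TC_{m,l}=(TV\oplus\RR^l)^{[m]}$, the class $[TC_{m,l}]$ pulls back to
$f^*[TV]=\xi$ on $M$.

Let $j:C_{m,l}\to U$ be given by Lemma \ref{kill}. The composite
$A\to U$ lifts to the universal cover of $U$, and so is null-homotopic,
$A$ being acyclic. Hence $j$ extends to $C^+$, and $M\to C^+\to U$ is
the required map. \qed
\medskip

Proof of Theorem \ref{flat}. Apply Proposition \ref{universal} to
$\xi=[TM]$. After multiplying $U$ by enough copies of $I$, we may
suppose $\dim U>2n+1$. The map $M\to U$ is then homotopic to the first
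component of a smooth embedding $M\to U\times[0,1/2)$ which meets the
boundary transversally and exactly in $\partial M$. The normal bundle is
stably trivial and of rank $c>n$, hence trivial. Thus $M\times\RR^c$ is
diffeomorphic to an open subset of $U\times[0,1/2)$.

The flat presentation gives a subanalytic triangulation of $U$. By the
uniqueness theorem of Shiota and Yokoi \cite{SY}, this polyhedron is PL
homeomorphic to $U$ with the PL structure of a smooth manifold. Also
$[0,1/2)=I/\{\pm1\}$. So $U\times[0,1/2)$ is PL homeomorphic to a
quotient of the required kind, and we let $\Omega$ be the inverse image
of the open set $M\times\RR^c$. \qed

\section{The Calabi-Yau construction: partitioning a degenerate fibre}

Fix $M$, $G$ and $\delta:\Omega\to T^s$ as in Theorem \ref{flat}. Let
$\det:G\to\{\pm1\}$ be the determinant. By a \emph{stratum} of a
reducible variety we mean a non-empty intersection of irreducible
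components. In this section we prove the following.

\begin{proposition}
\label{variety}
After replacing $G$ by a subgroup, there is a connected reduced
projective $G$-scheme $Z$ of pure dimension $n$, and a finite polyhedral
$G$-complex $N$ with $N/G$ PL homeomorphic to $M$, such that:
\begin{enumerate}
\item $Z$ is locally analytically isomorphic to the models $W_{\sigma}$.
\item The strata of $Z$ are smooth, irreducible and rational. They are
in equivariant, inclusion reversing bijection with the cells of $N$.
\item Every stratum contains a zero-dimensional stratum, and $G$ acts
freely on the set of zero-dimensional strata.
\item $\omega_Z$ has a nowhere vanishing section on which $G$ acts by
$\det$. If $M$ is closed and orientable, then $\det$ is trivial on $G$.
\end{enumerate}
\end{proposition}

We begin by making the projection to $\RR^c$ rational. A rational
polytope in $\Omega$ means a lift of a small rational polytope in $T^s$.
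Let $\Delta\subset\RR^{c+1}$ be the standard $c$-simplex.

\begin{lemma}
\label{rationalmodel}
There is an invariant finite union of rational polytopes
$P\subset\Omega$ and an invariant map $p=(p_0,\ldots,p_c):P\to\Delta$,
affine on each of them, with the following property. For every interior
point $b$ of $\Delta$, the fibre $p^{-1}(b)$ lies in the interior of
$P$, and $p^{-1}(b)/G$ is PL homeomorphic to $M$.
\end{lemma}

Proof. Let $p:\Omega/G\to\RR^c$ be the projection. Choose a finite
invariant rational simplicial complex $K\subset\Omega$ whose interior
contains the inverse image of the closed unit ball, and for which $K/G$
is a simplicial complex. Subdivide $K/G$ so that $p$ is affine on
simplices. Moving each new vertex slightly within its carrier is a PL
homeomorphism of $K/G$, so we may assume that all vertices are rational.

Choose $b_0$ in the open unit ball and outside the image of the
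$(c-1)$-skeleton. The face poset of $p^{-1}(b_0)$ is the poset of
simplices meeting it. This poset is unchanged by small perturbations of
$b_0$ and of the values of $p$ at the vertices. So we may make these
values rational, choose a small rational simplex around $b_0$, and
identify it with $\Delta$. We take $P$ to be its inverse image in $K$.
\qed
\medskip

Next we introduce the degeneration. The pencil $xyz=t(x^3+y^3+z^3)$ is
semistable near $t=0$. The dual complex of its central fibre is $T^1$,
divided into three edges. Exchanging $x$ and $y$ acts by $-1$ both on
$T^1$ and on the standard relative differential $\alpha$. The $s$-fold
fibre power over a neighbourhood of $t=0$ is toroidal, and its conical
complex is the cone over a cubical decomposition of $T^s$. The group $G$
acts on it, and acts by $\det$ on the logarithmic volume form
\[
\omega=\frac{dt}{t}\wedge\alpha_1\wedge\cdots\wedge\alpha_s.
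\]

Choose an admissible subdivision in which the image of each polytope of
$P$ is a union of simplices. We obtain a smooth $G$-variety $\shA$ with
a projective simple normal crossing divisor $B=\sum B_v$, whose dual
complex triangulates $T^s$. The form $\omega$ generates
$\omega_{\shA}(B)$. Each stratum $B_{\tau}=\bigcap_{v\in\tau}B_v$ is
rational, being birational to the product of a torus and some copies of
$\PP^1$.

The triangulation lifts to one of $P$, and $p$ is affine on each
simplex. We take the subdivision so fine that for every simplex $\tau$
of $P$, the star of $\delta(\tau)$ lifts homeomorphically to a star of
$\tau$ in $\Omega$. This is possible since $P$ is compact.

Define the \emph{colour} of a vertex $v$ of $P$ to be the largest $j$
with $p_j(v)>0$. Colours are $G$-invariant. Call a simplex of $P$
\emph{full} if it has vertices of all $c+1$ colours. Let $b\in\Delta$ be
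proportional to $(1,\epsilon,\ldots,\epsilon^c)$, and put $N=p^{-1}(b)$.

\begin{lemma}
\label{colour}
For small $\epsilon>0$, the map $\tau\mapsto\tau\cap N$ identifies the
poset of full simplices with the face poset of a polyhedral
decomposition of $N$.
\end{lemma}

Proof. Suppose $v_0,\ldots,v_c$ span a simplex, with $v_j$ of colour
$j$. The system $\sum a_jp(v_j)=(1,\epsilon,\ldots,\epsilon^c)$ is
triangular, with solution
$a_j=\epsilon^j(1+O(\epsilon))/p_j(v_j)>0$. So $N$ meets the interior of
this simplex. Each vertex of a full simplex $\tau$ lies in such a face,
and by taking an average we see that $N$ meets the interior of $\tau$.

Conversely, suppose $\tau$ has no vertex of colour $j$. For large $C$,
the function $C\sum_{i>j}p_i-p_j$ is non-negative at the vertices of
$\tau$. It is negative on $N$ when $\epsilon$ is small, so
$\tau\cap N=\emptyset$. \qed
\medskip

Proof of Proposition \ref{variety}. Choose an invariant Riemannian
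metric on $\shA$, and for small $\epsilon'>0$ set
$\rho_v(y)=\max\{0,\epsilon'-\operatorname{dist}(y,B_v)\}$. Let $\shU$
be the neighbourhood of $B$ on which $\sum\rho_v>0$. For $y\in\shU$, the
vertices with $\rho_v(y)>0$ span a simplex. Using the normalized
$\rho_v$ as barycentric coordinates, we obtain an equivariant map
$\rho:\shU\to T^s$, which sends each $B_{\tau}$ into the open star of
$\tau$. Put
\[
\shU_{\Omega}=\{(y,w)\in\shU\times\Omega\ |\ \rho(y)=\delta(w)\}.
\]
This is Hausdorff and maps by a local homeomorphism to $\shU$, so it is
a complex manifold with a $G$-action.

For a full simplex $\tau$, the lift of the star of $\delta(\tau)$
defines a compact submanifold $Z_{\tau}\subset\shU_{\Omega}$ mapping
isomorphically to $B_{\delta(\tau)}$. Let $Z$ be the union of the
$Z_{\tau}$, with its reduced structure. It is finite over $B$, and hence
projective.

Let $(y,w)\in Z_{\tau}$. The vertices $v$ with $y\in B_v$ span a simplex
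containing $\delta(\tau)$; let $\sigma$ be its lift containing $\tau$.
Since $\tau$ meets $N$, which lies in the interior of $P$, $\sigma$ is a
simplex of $P$. The point $w$ lies in its open star. It follows that
$(y,w)\in Z_{\tau'}$ exactly when $\tau'$ is a full face of $\sigma$.
Partition the vertices of $\sigma$ by colour, and let $z_v$ be local
equations for the corresponding branches of $B$. Near $(y,w)$ we then
have
\[
Z=\{x_0=\cdots=x_c=0\}.
\]
This is $W_{\sigma}$ times a smooth factor, of dimension
$(s+1)-(c+1)=n$, and is thus a germ of a model of the same form. This
proves (1). It also shows that the strata are the $Z_{\tau}$, so (2)
follows from Lemma \ref{colour}.

A full simplex is a face of a full $s$-simplex, which gives a
zero-dimensional stratum. By admissibility, an element of $G$ preserving
an $s$-simplex of $T^s$ fixes it pointwise, and so is trivial. This
proves (3). The residue of $\omega$ along $x_0,\ldots,x_c$, in this
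order, is a generator of $\omega_Z$. As $G$ preserves colours, it acts
on this generator by $\det$.

Finally, $N/G$ is PL homeomorphic to $M$ by Lemma \ref{rationalmodel},
so $G$ permutes the connected components of $N$ transitively. Replace
$N$ by one of them, $Z$ by the corresponding component, and $G$ by the
stabilizer. Let $\Omega^0$ be the component of $\Omega$ containing $N$,
and let $G^0\supseteq G$ be its stabilizer in the original group. If $M$
is closed and orientable, then
$H^s_c(\Omega^0,\QQ)^{G^0}=H^s_c(M\times\RR^c,\QQ)\ne0$. Hence $G$
preserves orientation, which completes (4). \qed

\section{The Calabi-Yau construction: smoothing and contraction}

Let $Z$ be as in Proposition \ref{variety}. Embed it equivariantly in a
projective space $\PP$ with a linear $G$-action. Since $Z$ is a local
complete intersection, it has a normal bundle $\shN$. Let
\[
\shL=\shO_{\PP}(m)\otimes\det,
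\]
where $m$ is a large multiple of $|G|$. An element $g$ fixing a point of
$Z$ acts on the fibre of $\shL$ there by $\det g$, and
\begin{equation}
\label{vanishing}
H^i(Z,\shL^k)=H^i(Z,\shN\otimes\shL^k)=0\qquad(i,k>0).
\end{equation}

A section $h$ of $\shN\otimes\shL$ defines locally a first order
deformation $x_j=th_j$ of $Z$. By Proposition \ref{variety}, (3), Serre
vanishing and averaging, an invariant section can take any prescribed
values at one zero-dimensional stratum from each orbit. So we may fix an
invariant $h$ for which all the $h_j$ are units at every
zero-dimensional stratum.

\begin{lemma}
\label{contract}
There is an affine $G$-scheme of finite type with a fixed point $0$
whose blow-up $Y$ at $0$ has exceptional divisor $Z$, with conormal
bundle $\shL|_Z$. Near each zero-dimensional stratum, $(Y,Z)$ has the
form described in Lemma \ref{local}.
\end{lemma}

Proof. Let $\LL$ be the total space of $\shL^{-1}$ over $\PP$, with
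local fibre coordinate $t$. We construct compatible invariant subschemes
$Z_k\subset\{t^{k+1}=0\}$, each locally a flat deformation of $Z$ over
$\CC[t]/(t^{k+1})$. Let $Z_1$ be defined by $h$. Extensions of $Z_{k-1}$
exist locally, as $Z$ is a local complete intersection, and form a
torsor under $\shN\otimes\shL^k$. By (\ref{vanishing}), the global
extensions form a non-empty affine space. We take for $Z_k$ a fixed
point of $G$ in this space.

Now $\LL$ is the blow-up at the origin of the Veronese cone in the
affine space $\Aff=H^0(\PP,\shL)^*$. Let $R$ be the henselization of
$\shO_{\Aff,0}$, and $\hat R$ its completion. By Grothendieck's
existence theorem, the $Z_k$ come from a closed subscheme of the blow-up
of $\operatorname{Spec}\hat R$. Since $t$ is a non-zero-divisor on this
subscheme, it is the strict transform of the subscheme defined by an
invariant ideal $J\subset\hat R$.

It remains to make $J$ algebraic. Choose finite-dimensional graded
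$G$-modules $F_0$ and $F_1$ of generators and relations for the ideal of
initial forms of $J$. They lift to an equivariant complex
\[
F_1\otimes\hat R\longrightarrow F_0\otimes\hat R\longrightarrow\hat R
\]
in which the second map has image $J$. The two maps are elements of the
completions of finite $R^G$-modules. The vanishing of their composite is
therefore expressed by finitely many polynomial equations over $R^G$. By
Artin approximation \cite{Ar}, there is an equivariant complex over $R$
agreeing with this one to any prescribed order. It is defined on an
invariant affine \'etale neighbourhood of $0$.

The new generators have the same initial forms, and all relations among
these forms still lift. So the new generators are a standard basis, and
their strict transforms define the blow-up $Y$ of the subscheme they cut
out. If the order of approximation is large, then $Y\cap\{t^2=0\}=Z_1$.
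Thus $Y$ is locally a deformation $x_j=tu_j$ of $Z$ whose first order
part is given by $h$, and the last assertion follows. \qed
\medskip

From now on we freely shrink the affine scheme around $0$.

\begin{lemma}
\label{lc}
$Y$ is normal and Gorenstein, $(Y,Z)$ is log canonical, and its log
canonical centres are the strata of $Z$. Moreover, $G$ acts freely on
$Y$ in codimension one.
\end{lemma}

Proof. $Y$ is a local complete intersection, and is smooth at the smooth
points of $Z$. A divisor in its singular locus which meets $Z$ would
contain a codimension one stratum of $Z$, and hence a zero-dimensional
stratum. This contradicts Lemma \ref{local}, so $Y$ is normal.

Let $\Gamma$ be an effective Cartier divisor on $Y$, possibly zero,
containing no zero-dimensional stratum. On each component of $Z$, the
conductor plus $\epsilon\Gamma$ is log canonical for small $\epsilon>0$.
By inversion of adjunction \cite{Ka}, $(Y,Z+\epsilon\Gamma)$ is log
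canonical near $Z$. Hence $(Y,Z)$ is log canonical, and no such $\Gamma$
contains a log canonical centre meeting $Z$. So every such centre passes
through a zero-dimensional stratum. The pair is toric there, and the
centre is therefore a stratum.

Suppose $g\ne1$ fixes pointwise a prime divisor meeting $Z$. This
divisor contains no stratum, by Proposition \ref{variety}, (3). So it
passes through a smooth point $z$ of $Z$ at which $g$ acts on $T_zZ$ as
a non-trivial pseudo-reflection. Then $g$ acts non-trivially on the
generator of $\omega_Z$, which gives $\det g=-1$. By the choice of
$\shL$, $g$ also acts by $-1$ on the normal line to $Z$ at $z$. Its
fixed locus thus has codimension two at $z$, a contradiction. \qed
\medskip

Proof of Theorem \ref{main}. Let
$\tilde X=\operatorname{Spec}H^0(Y,\shO_Y)$. This is normal, and
$\nu:Y\to\tilde X$ contracts the connected divisor $Z$ to a point and is
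an isomorphism elsewhere. Set $X=\tilde X/G$.

(a) By (\ref{vanishing}) and the theorem on formal functions, the
generator of $\omega_Z$ extends to a generator of $\omega_Y(Z)$, which
we may take to transform by $\det$. So $K_{\tilde X}\sim0$ and
$K_Y+Z=\nu^*K_{\tilde X}$. By Lemma \ref{lc}, $\tilde X$ is log
canonical, is klt away from one point, and is \'etale over $X$ in
codimension one. The square of the generator descends to $X$, and so
does the generator itself if $\det$ is trivial. Now apply
\cite[Proposition 5.20]{KM}.

(b) Let $Y^0\subseteq Y$ be the open set on which $(Y,Z)$ is toroidal.
It contains all zero-dimensional strata. By Lemma \ref{local}, its
conical complex is the cone over a complex of products of simplices with
the same face poset as $N$. Comparing barycentric subdivisions, we see
that this complex is equivariantly PL homeomorphic to $N$.

An admissible subdivision gives a modification $Y^1\to Y^0$ with simple
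normal crossing boundary $E$, whose dual complex is again $N$. Each
stratum of $E$ dominates a stratum of $Z$. So the open set
$Y^2\subseteq Y^1$ on which $G$ acts freely meets every stratum of $E$.
The quotient $Y^2/G$ is smooth. The image of $E$ in it has simple normal
crossings, and has dual complex $N/G$.

Complete $Y^2/G$ to a log resolution $X'\to X$, and let $E'$ be the sum
of the divisors of discrepancy $-1$ on $X'$. Any stratum of $E'$ is the
centre of a log canonical place of $X$. This place is the restriction of
a log canonical place of $(Y,Z)$, by the proof of
\cite[Proposition 5.20]{KM}. By Lemma \ref{lc} the centre of the
latter meets $Y^0$, so its centre on $Y^1$ exists and is a stratum of
$E$. Thus every stratum of $E'$ meets $Y^2/G$. It follows that
$\D(0\in X)$ is PL homeomorphic to $N/G$, and hence to $M$.

(c) All log canonical centres of $(Y,Z)$ lie in the Cartier divisor $Z$.
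So $Y$ is klt, and $Y$ and $Y/G$ have rational singularities. Using
(\ref{vanishing}) and formal functions once more, we get for $i>0$
\[
R^i\pi_*\shO_{X'}\cong(R^i\nu_*\shO_Y)^G\cong H^i(Z,\shO_Z)^G.
\]
The components of $Z$ are locally coordinate subspaces, so the
Mayer-Vietoris complex of this closed covering resolves $\shO_Z$. The
strata are smooth and rational, so $H^i(Z,\shO_Z)$ is the cohomology of
the nerve. The simplices of the nerve are the sets of vertices of $N$
lying in a common cell. Sending such a set to the smallest cell
containing it is an equivariant map which is a homotopy equivalence.
Hence $H^i(Z,\shO_Z)^G=H^i(N,\CC)^G=H^i(M,\CC)$. \qed

\begin{corollary}
\label{rational}
Every finite $\QQ$-acyclic complex is homotopy equivalent to the dual
complex of a rational log canonical singularity. In particular, every
finitely presented group $\Pi$ with $H_1(\Pi,\QQ)=H_2(\Pi,\QQ)=0$ is the
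fundamental group of such a dual complex.
\end{corollary}

Proof. Apply Theorem \ref{main} to a smooth regular neighbourhood of the
complex in a Euclidean space. For the second statement, the rational
second homology of a presentation complex of $\Pi$ is spanned by
spherical classes. Attaching three-cells along a basis makes the complex
$\QQ$-acyclic. \qed
\medskip

This bears on \cite[Question 7.8]{FM}, which asks about the fundamental
groups of rational log canonical singularities. In this respect they do
not resemble klt singularities, whose dual complexes are contractible
\cite[Theorem 2]{dFKX}.

\section{An example, and the obstruction for polyhedral complexes}

Consider $M=\CC\PP^2$. It is a fibre of $\operatorname{Sym}^3E\to E$,
and so has trivial normal bundle there. In Theorem \ref{flat} we can
therefore take $G=S_3$, $c=2$, and
\[
\Omega=\{(a_1,a_2,a_3)\in E^3\ |\
\hbox{$a_1+a_2+a_3$ lies in a small disc around $0$}\}.
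\]
We obtain a five-dimensional log canonical singularity with $K_X\sim0$
and dual complex $\CC\PP^2$. The first Pontryagin class appears only on
dividing by $S_3$. We now show that no choice of smooth toric
components, meeting with normal crossings, could have produced it.

\begin{definition}[cf. \cite{FM}]
A \emph{smooth polyhedral complex} of dimension $n$ is a finite
polyhedral complex whose cells are smooth lattice polytopes, glued along
faces by integral affine isomorphisms, with the following property. Each
vertex lies on exactly $n+1$ edges, and the cells containing it
correspond bijectively to the proper subsets of these edges.
\end{definition}

Proof of Theorem \ref{obstruction}. The polarized toric varieties of the
cells glue to a projective scheme $Z\subset\PP$, defined over $\RR$.
Each vertex gives an affine chart $\{z_0\cdots z_n=0\}$, where the $z_i$
are the monomials of the primitive edge vectors. Let $M\subset Z(\RR)$
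be the non-negative part. The moment maps identify it with the given
complex. In each chart it is the boundary of the positive orthant, so it
is a closed topological manifold. Let $\shN$ be the normal bundle of
$Z$.

We first compute the Pontryagin classes of $M$. On a real affine open
set containing $\PP(\RR)$, write the conormal bundle of $Z$ as the image
of an idempotent matrix. This matrix lifts to a real analytic idempotent
on a neighbourhood of $M$ in $\PP(\RR)$. Lifting the generators of the
conormal bundle as well, and using Nakayama's lemma, we obtain on this
neighbourhood a bundle $F$ extending $\shN$, with a section $f$ whose
components generate the ideal of $Z$. In suitable local coordinates
$(z,w)$ and a suitable frame, $f=(z_0\cdots z_n,w)$.

At a point of $M$ which is singular on $Z$, the first component of this
frame identifies the cokernel of $df$ with $\RR$. The resulting
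orientation does not depend on the chart. Indeed, each $z_i$ vanishing
at the point generates the ideal of a branch of $Z$ and is non-negative
on $M$, so it is determined up to a positive unit. By a partition of
unity, there is a smooth section $h$ of $F$ which is positive in this
cokernel at all such points. Consider
\[
Y=\{(y,t)\in\PP(\RR)\times\RR\ |\ f(y)=th(y)\}.
\]
Near $M\times\{0\}$ this is cut out transversally, so
$[TY]=[T\PP(\RR)]-[F]$. Near a singular point of $Z$ in $M$, the $z_i$
are coordinates on $Y$, and $t$ is a positive multiple of
$z_0\cdots z_n$. The regions where all $z_i\ge0$ near such points, and
where $t\ge0$ near the other points of $M$, fit together to form a
manifold with corners whose boundary is $M$. Thus $M$ is bicollared in
$Y$. By the topological invariance of rational Pontryagin classes
\cite{No},
\begin{equation}
\label{pont}
p_i(M)=p_i(TY)|_M=(-1)^ic_{2i}(T\PP|_Z-\shN)|_M.
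\end{equation}

We next show that Chern classes of algebraic bundles vanish on $M$.
Squaring all monomials defines an endomorphism $\psi$ of $Z$. The strata
of $Z$ are smooth projective toric varieties. Their odd cohomology
vanishes, and their cohomology in degree $2k$ has Hodge type $(k,k)$ and
is multiplied by $2^k$ under $\psi^*$. By the Mayer-Vietoris spectral
sequence, $\psi^*$ acts by $2^k$ on the $k$-th graded piece of the Hodge
filtration of $H^*(Z,\CC)$. In particular, $\psi^*-1$ is invertible on
the first step $\operatorname{Fil}^1H^*(Z,\CC)$ of this filtration.

On the other hand, $\psi$ preserves each closed cell of $M$, so its
restriction to $M$ is homotopic to the identity. Restriction to $M$
therefore kills $\operatorname{Fil}^1H^*(Z,\CC)$. Every algebraic vector
bundle on $Z$ is pulled back from the product of a Grassmannian and a
projective space, so its Chern classes of positive degree lie in
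$\operatorname{Fil}^1$. By (\ref{pont}), $p_i(M)=0$ rationally for all
$i>0$. \qed

\end{document}
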